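\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}

\begin{document}

\title[Abundance and Chern numbers]{Abundance and Chern numbers on varieties with nef anticanonical bundle}
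\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a nef anticanonical bundle of numerical dimension $\nu$ on a projective manifold is semiample as soon as some Chern number divisible by $c_1^\nu$ is non-zero. More generally, bigness in the Basepoint free theorem may be replaced by the condition that the degree of the Hilbert polynomial equals the numerical dimension. The results hold in every dimension and for real divisors.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $(X,\Delta)$ be a complex projective klt pair and let $L$ be a nef $\Q$-divisor such that $L-(K_X+\Delta)$ is nef. If $L$ is big, then it is semiample by the Basepoint free theorem. If $K_X+\Delta$ is pseudoeffective, then $L$ is numerically equivalent to a semiample divisor by the recent preprints \cite{OAIa,OAIb} on the Abundance and Generalised Abundance Conjectures.

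The basic case outside these two results is $L={-}K_X$. The existence of effective divisors in this class was studied in \cite{LMPTX,Mul23,OAIc}. Semiampleness, however, fails already on the blowup of $\PP^2$ at nine very general points, and one would like to know what is responsible for the failure. Our first result shows that it can occur only if a whole collection of Chern numbers vanishes.

\begin{thmA}\label{thm:A}
Let $X$ be a projective manifold such that ${-}K_X$ is nef of numerical dimension $\nu$. If some Chern number of the form $c_1^\nu\cdot c_{i_1}\cdots c_{i_s}$ of $X$ is non-zero, then ${-}K_X$ is semiample.
\end{thmA}

When ${-}K_X$ is semiample, these numbers are, up to a positive factor, the Chern numbers of a general fibre of the associated fibration. Thus Theorem \ref{thm:A} characterises numerically all anticanonical fibrations whose fibre has a non-zero Chern number. This includes fibrations in K3 surfaces, in hyperk\"ahler manifolds, and in Calabi-Yau manifolds of even dimension or of non-zero Euler number. In contrast to the example of nine points, we obtain:

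\begin{corA}\label{cor:B}
Let $X$ and $X'$ be deformation equivalent projective manifolds with nef anticanonical bundles. Assume that ${-}K_X$ is semiample and that a general fibre of the associated fibration has a non-zero Chern number. Then ${-}K_{X'}$ is semiample.
\end{corA}

Theorem \ref{thm:A} is a special case of a Basepoint free theorem without bigness. The polynomial $t\mapsto\chi(X,tL)$ makes sense for every $\R$-Cartier divisor $L$, and for $L$ nef its degree is at most the numerical dimension $\nu(X,L)$.

\begin{thmA}\label{thm:C}
Let $(X,\Delta)$ be a projective klt pair and let $L$ be a nef $\R$-Cartier divisor of numerical dimension $\nu$ such that $L-(K_X+\Delta)$ is nef. Assume that
\begin{enumerate}[\normalfont (a)]
\item the polynomial $\chi(X,tL)$ is non-zero of degree $\nu$, or
\item $X$ is smooth and some number $L^\nu\cdot c_{i_1}(X)\cdots c_{i_s}(X)$ is non-zero.
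\end{enumerate}
Then $L$ is semiample.
\end{thmA}

For big $L$ condition (a) is automatic. If ${-}(K_X+\Delta)$ is nef, then $L-(K_X+\Delta)$ is nef for every nef $L$. Since $L$ need not be rational, the result goes beyond Generalised Abundance also on Calabi-Yau manifolds: a real class satisfying (b) is a convex combination of rational nef classes.

Behind these statements lies a structure theorem which needs no assumption on Chern numbers. One may think of $L^\nu$ as the class of a \emph{virtual fibre} of dimension $\dim X-\nu$. The largest actual $L$-trivial subvariety through a very general point is the fibre $F$ of the nef reduction of $L$. Its codimension is the nef dimension $n(X,L)\geq\nu$. We show that the virtual fibre has the numerical invariants of the product of $F$ with an \emph{abelian variety}.

\begin{thmA}\label{thm:D}
Let $(X,\Delta)$ be a projective klt pair and let $L$ be a nef $\R$-Cartier divisor such that $L-(K_X+\Delta)$ is nef. Set $\nu:=\nu(X,L)$ and $d:=n(X,L)$, and let $F$ be a very general fibre of the nef reduction of $L$. Then for every ample Cartier divisor $B$ there exists $c>0$ such that the following identities of polynomials in $k$ hold.
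\begin{enumerate}[\normalfont (a)]
\item We have
$$\lim_{t\to\infty}\frac{\chi(X,tL+kB)}{t^\nu}=c\,k^{d-\nu}\,\chi(F,kB|_F).$$
\item If $X$ is smooth, then for every polynomial $\gamma$ in the Chern classes,
$$\frac1{\nu!}\int_X\gamma(X)\,e^{kB}\,L^\nu=c\,k^{d-\nu}\int_F\gamma(F)\,e^{kB}.$$
\end{enumerate}
\end{thmA}

The right hand side of (b) vanishes if $\gamma$ is homogeneous of degree larger than $\dim F$. Hence characteristic classes produce subvarieties:

\begin{corA}\label{cor:E}
In Theorem \ref{thm:D} let $X$ be smooth of dimension $n$, and assume that $\gamma(X)\cdot L^\nu\cdot B^{n-\nu-i}\neq0$ for some $\gamma$ which is homogeneous of degree $i$. Then $X$ is covered by subvarieties of dimension at least $i$ on which $L$ is numerically trivial.
\end{corA}

The assumptions are sharp. Let $S$ be the blowup of $\PP^2$ at nine very general points. The anticanonical bundle of $S\times\PP^{\nu-1}$ has numerical dimension $\nu$ and Hilbert polynomial of degree $\nu-1$, and it is not semiample. The examples of Mumford and Zariski \cite[1.5.2 and 2.3.A]{Laz04} show that in Theorem \ref{thm:C} one can neither drop the nefness of $L-(K_X+\Delta)$ nor allow log canonical pairs. Finally, if $P$ is a non-torsion numerically trivial line bundle on a simple abelian variety $T$, then the anticanonical bundle of $\PP(\OO_T\oplus P)$ has $d-\nu=\dim T$.

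We do not prove Nonvanishing or bound the Iitaka dimension when all the numbers in Theorem \ref{thm:C} vanish. In that case Chern numbers cannot decide semiampleness, since $S$ deforms to a rational elliptic surface.

\medskip

\noindent{\sc Overview of techniques and related work.}
On threefolds, the use of Riemann-Roch and of the second Chern class to produce sections is classical: see \cite{Wil89,Ogu93} for Calabi-Yau threefolds and \cite{BP04,LMPTX} for the anticanonical class. In general, Kawamata-Viehweg vanishing leaves the groups $H^i(X,mL)$ with $i\leq\dim X-\nu$ uncontrolled, so a large Euler characteristic does not directly give sections. In numerical dimension one this difficulty is treated analytically in \cite{LP18,LMPTX}; see also \cite{Du26}. For rational $L$ and pseudoeffective $K_X+\Delta$, the numerical version of Theorem \ref{thm:C} is contained in \cite{OAIb}. Our proofs do not use \cite{OAIa,OAIb,OAIc}.

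We count the sections of an ample divisor $H$ close to $tL+B$, for $t\gg0$, in two ways. The first is Riemann-Roch. The second is to expand a section in a power series along $F$. Its leading exponent is a lattice point of a convex body $Q\subseteq\R^d$, and its leading coefficient lies in $H^0(F,B|_F)$. The body $Q$ is a relative form of the infinitesimal Newton-Okounkov bodies of \cite{LM09,KL17}. By the theorem of Ein, K\"uchle and Lazarsfeld on Seshadri constants \cite{EKL95}, it contains a simplex whose size tends to infinity with $t$.

The main point is that for almost all lattice points of $Q$, \emph{every} leading coefficient occurs. We prove this in Sections \ref{sec:lifting} and \ref{sec:full} by improving the singularities of leading coefficients in small steps, in the spirit of the extension theorems of \cite{Siu98,HM06}. It follows that $h^0(X,H)$ is asymptotic to $\vol(Q)\cdot h^0(F,B|_F)$. The volume is homogeneous in $H$, and this explains the monomial $k^{d-\nu}$ in Theorem \ref{thm:D}. In Section \ref{sec:D} we extend the count to differential forms by a duality argument.

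\section{Preliminaries}

We work over $\C$ and follow \cite{KM98,Laz04}. Boundaries of pairs are effective $\Q$-divisors, and $\N$ contains $0$. An $\R$-Cartier divisor is \emph{semiample} if it is a non-negative real combination of semiample Cartier divisors. For $\Q$-Cartier divisors this is the usual notion.

\subsection{Hilbert polynomials}

Let $\EE$ be a locally free sheaf on a projective variety $X$. By Riemann-Roch \cite[\S18.3]{Ful98}, the number $\chi(X,\EE(D))$ is a polynomial function of the numerical class of the Cartier divisor $D$, so it extends to $N^1(X)_\R$. If $L$ is nef of numerical dimension $\nu$, then $L^{\nu+1}\equiv0$. Hence there is a polynomial $P_\EE$ on $N^1(X)_\R$ such that
\begin{equation}\label{eq:P}
\chi\big(X,\EE(tL+\xi)\big)=P_\EE(\xi)\,t^\nu+O(t^{\nu-1})\quad\text{as }t\to\infty,
\end{equation}
uniformly for $\xi$ in a bounded set. If $X$ is smooth, then
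\begin{equation}\label{eq:HRR}
P_\EE(\xi)=\frac1{\nu!}\int_X\ch(\EE)\td(X)\,e^\xi\,L^\nu .
\end{equation}

\subsection{The nef reduction}

A nef $\R$-Cartier divisor $L$ on a normal projective variety $X$ has a \emph{nef reduction}. This is a dominant almost holomorphic map with connected fibres such that $L$ is numerically trivial on a very general fibre, and is positive on each non-contracted curve through a very general point. See \cite{BCE}, and \cite[Theorem 2.9]{CTX15} for real divisors. The dimension of the base is $n(X,L)$.

\begin{lem}\label{lem:model}
Let $(X,\Delta)$ be a projective klt pair and let $L$ be a nef $\R$-Cartier divisor with $n(X,L)>0$. Then there exist a log resolution $\pi\colon Y\to X$ and a fibration $g\colon Y\to Z$ onto a projective manifold, birationally equivalent to the nef reduction, with the following properties.
\begin{enumerate}[\normalfont (a)]
\item We have $\pi^*L\equiv g^*L_Z$ for a nef $\R$-divisor $L_Z$.
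\item There are numerically independent Cartier divisors $M_i$ on $X$, divisors $M_i'$ on $Z$ and real numbers $x_i$ such that
$$\textstyle\pi^*M_i\sim g^*M_i',\qquad L\equiv\sum x_iM_i,\qquad L_Z\equiv\sum x_iM_i'.$$
\item If $A$ is an ample $\Q$-divisor on $Z$ and $o\in Z$ is very general, then the Seshadri constant $\varepsilon(tL_Z+A;o)$ tends to infinity with $t$.
\end{enumerate}
\end{lem}

\begin{proof}
By flattening, the nef reduction has an equidimensional model $X'\to Z$, where $X'$ is normal and dominates $X$, and $Z$ is smooth. The pullback of $L$ is nef and all fibre cycles are numerically equivalent, so it is numerically trivial on every fibre. On such a fibration a relatively numerically trivial divisor is numerically a pullback \cite[Theorem 1.2]{Leh15}; see also \cite[Lemma 3.1]{LP20}. Any log resolution $Y$ dominating $X'$ then satisfies (a).

The classes in $N^1(X)_\R$ whose pullback lies in $g^*N^1(Z)_\R$ form a rational subspace containing $L$. Choose a basis of it given by Cartier divisors $M_i$. After passing to multiples, we have $\pi^*M_i-g^*M_i'\in\Pic^0(Y)$ for some $M_i'$. As $X$ has rational singularities, $\Pic^0(Y)=\pi^*\Pic^0(X)$. Twisting the $M_i$ gives (b).

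For (c), let $W\subseteq Z$ be a subvariety of dimension $j\geq1$ through a very general point. Every curve through this point has positive $L_Z$-degree, so $L_Z\cdot A^{j-1}\cdot W>0$. Fix $a>0$. The subvarieties with $A^j\cdot W\leq a$ represent finitely many numerical classes. Hence, for $t$ large independently of $W$,
$$(tL_Z+A)^j\cdot W\geq\max\{A^j\cdot W,\ tL_Z\cdot A^{j-1}\cdot W\}\geq a .$$
By \cite[Theorem 3.1]{EKL95}, an ample $\Q$-divisor $A'$ with $A'^j\cdot W\geq(j\alpha)^j$ for all such $W$ has Seshadri constant at least $\alpha$ at a very general point. For each $t\in\N$ we apply this to a $\Q$-divisor $A'$ such that $A'-(tL_Z+A)$ and $2(tL_Z+A)-A'$ are ample. This proves (c).
\end{proof}

\subsection{Varieties with nef anticanonical class}

\begin{lem}\label{lem:albanese}
Let $(F,\Delta_F)$ be a projective klt pair such that ${-}(K_F+\Delta_F)$ is nef and $H^1(F,\OO_F)\neq0$. Then $\chi(F,\OO_F)=0$. If $F$ is smooth, then all its Chern numbers vanish.
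\end{lem}

\begin{proof}
By \cite{Cao19} and \cite[Theorem A]{Wan22}, the Albanese map $\alpha$ of $F$ is a locally constant fibration. That is, $F\simeq(\C^q\times F')/\Lambda$, where the lattice $\Lambda\subseteq\C^q$ acts diagonally. Here $q>0$. The sheaves $R^i\alpha_*\OO_F$ are flat vector bundles on $\C^q/\Lambda$, so their Euler characteristics vanish. If $F$ is smooth, a constant vector field on $\C^q$ descends to a holomorphic vector field on $F$ without zeroes. Then all Chern numbers vanish by Bott's theorem \cite{Bot67}.
\end{proof}

\subsection{Abundant divisors}

For $L={-}(K_X+\Delta)$ the following result is due to Kawamata \cite[Theorem 6.1]{Kaw85}. The general case is the semiampleness theorem of \cite{Cha22}, applied to the generalised klt pair with nef part $L-(K_X+\Delta)$.

\begin{thm}\label{thm:abundant}
Let $(X,\Delta)$ be a projective klt pair and let $L$ be a nef $\Q$-Cartier divisor such that $L-(K_X+\Delta)$ is nef and $\kappa(X,L)=\nu(X,L)$. Then $L$ is semiample.
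\end{thm}

\subsection{Convex bodies}

We set $\one:=(1,\dots,1)\in\R^d$, we write $|v|:=\sum v_i$ for $v\in\R^d_{\geq0}$, and we denote by $\Sigma:=\{v\in\R_{\geq0}^d\mid |v|\leq1\}$ the standard simplex.

\begin{lem}\label{lem:convex}
Let $Q\subseteq\R^d$ be a compact convex set containing $\rho\Sigma$, where $\rho>0$.
\begin{enumerate}[\normalfont (a)]
\item For $a,b\geq0$ we have $aQ+[0,b]^d\subseteq(a+bd/\rho)Q$.
\item For $a\geq d/\rho$ we have
$$(a-d/\rho)^d\vol(Q)\leq\#(aQ\cap\Z^d)\leq(a+d/\rho)^d\vol(Q).$$
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) holds since $[0,b]^d\subseteq bd\Sigma$. Let $v$ run through $aQ\cap\Z^d$. By (a), the cubes $v+[0,1]^d$ lie in $(a+d/\rho)Q$, and the cubes $v-[0,1]^d$ cover $(a-d/\rho)Q$. This gives (b).
\end{proof}

\section{Lifting leading coefficients}\label{sec:lifting}

In this section we give a criterion for the existence of a section with a prescribed leading term along a fibre.

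Let $g\colon Y\to Z$ be a fibration between projective manifolds with $d=\dim Z>0$. Let $o\in Z$ be a point over which $g$ is smooth, and set $G:=g^{-1}(o)$. Fix local coordinates $z_1,\dots,z_d$ centred at $o$. We order $\N^d$ by comparing the vectors $(|v|,v_1,\dots,v_{d-1})$ lexicographically.

Near a point of $G$, complete the $z_i$ to coordinates $(y,z)$ on $Y$. In a local frame, a non-zero section $s$ of a line bundle $\OO_Y(M)$ has an expansion
$$s=\sum_{v\in\N^d}s_v(y)\,z^v.$$
Let $\val(s)$ be the smallest $v$ with $s_v\neq0$. It depends neither on these local choices nor on the point of $G$. The functions $s_{\val(s)}$ glue to a section of $\OO_G(M)$, the \emph{leading coefficient} of $s$.

For an effective $\Q$-divisor $D=\frac1k\operatorname{div}(s)$ we set $\val(D):=\frac1k\val(s)$, and we let $D_G$ be $\frac1k$ times the divisor of the leading coefficient of $s$. Both are additive in $D$. If the support of $D$ does not contain $G$, then $\val(D)=0$ and $D_G=D|_G$.

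\begin{dfn}
A vector $v\in\N^d$ is \emph{full} for $M$ if every non-zero section of $\OO_G(M)$ is the leading coefficient of some $s\in H^0(Y,M)$ with $\val(s)=v$.
\end{dfn}

The following lemma is a standard use of adjoint ideals.

\begin{lem}\label{lem:onestep}
Let $S$ be a smooth prime divisor on a projective manifold $W$, let $D$ be an effective $\Q$-divisor whose support does not contain $S$, and let $M$ be a divisor such that $M-(K_W+S+D)$ is ample. If $0\leq b<1$, then every section of $\OO_S(M)\otimes\JJ(D|_S)$ extends to a section of $\OO_W(M)\otimes\JJ(D+bS)$.
\end{lem}

\begin{proof}
Let $\mu\colon W'\to W$ be a log resolution of $S+D$ and let $S'$ be the strict transform of $S$. Set $T:=K_{W'/W}-(\mu^*S-S')-\lfloor\mu^*D\rfloor$. Then
$$\mu^*M+T-S'=K_{W'}+\{\mu^*D\}+\mu^*(M-K_W-S-D).$$
By Kawamata-Viehweg vanishing, the sections of $(\mu^*M+T)|_{S'}$ extend to $W'$. We conclude since $T|_{S'}=K_{S'/S}-\lfloor\mu^*D|_{S'}\rfloor$ and $T\leq K_{W'/W}-\lfloor\mu^*(D+bS)\rfloor$.
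\end{proof}

\begin{prop}\label{prop:lifting}
Let $M$ be a divisor on $Y$ and let $v\in\N^d$. Assume that there is an effective $\Q$-divisor $D$ such that $A:=M-(K_Y+D)$ is ample, $\val(D)=v+\one$, and $(G,D_G)$ is klt. Then $v$ is full for $M$.
\end{prop}

\begin{proof}
Let $\beta\colon Y_0\to Y$ be the blowup of $G$, with exceptional divisor $Y_1=G\times\PP^{d-1}$. View the $z_i$ as homogeneous coordinates on $\PP^{d-1}$, and set $Y_{i+1}:=Y_i\cap\{z_i=0\}$ for $1\leq i<d$. Then $Y_d=G$. A section with $\val(s)=w$ has successive vanishing orders $(|w|,w_1,\dots,w_{d-1})$ along this flag, and the section which remains on $Y_d$ is its leading coefficient.

Fix a rational number $0<\varepsilon\ll1$. Set $N_0:=\beta^*M$ and
$$D_0:=(1-\varepsilon)\beta^*D-(d-1)Y_1\geq0.$$
For $1\leq i\leq d$, let $b_i$ be the coefficient of $Y_i$ in $D_{i-1}$, and set
$$D_i:=(D_{i-1}-b_iY_i)|_{Y_i},\qquad N_i:=(N_{i-1}-\lfloor b_i\rfloor Y_i)|_{Y_i}.$$
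With $\varepsilon_1:=\varepsilon(|v|+d)$ and $\varepsilon_{i+1}:=\varepsilon(v_i+1)$ we have
$$b_1=|v|+1-\varepsilon_1,\qquad b_{i+1}=v_i+1-\varepsilon_{i+1}.$$
In particular, $(\lfloor b_1\rfloor,\dots,\lfloor b_d\rfloor)=(|v|,v_1,\dots,v_{d-1})$.

We claim that the divisors
$$A_i:=N_{i-1}-\lfloor b_i\rfloor Y_i-\big(K_{Y_{i-1}}+Y_i+D_{i-1}-b_iY_i\big)$$
on $Y_{i-1}$ are ample. Indeed, $A_1=\beta^*(A+\varepsilon D)-\varepsilon_1Y_1$ is ample for small $\varepsilon$. By adjunction, $A_{i+1}\sim_\Q A_i|_{Y_i}-\varepsilon_{i+1}Y_{i+1}$. So for $i\geq2$ the class of $A_i$ on $G\times\PP^{d-i+1}$ is the sum of the pullback of the ample class $(A+\varepsilon D)|_G$ and of the hyperplane class with the coefficient
$$\varepsilon_1-\varepsilon_2-\dots-\varepsilon_i\geq\varepsilon(v_d+1)>0.$$
This shows the claim.

Now apply Lemma \ref{lem:onestep} to $Y_i\subseteq Y_{i-1}$ with $b=\{b_i\}$. It shows that each non-zero section of $\OO_{Y_i}(N_i)\otimes\JJ(D_i)$ is induced by a section of $\OO_{Y_{i-1}}(N_{i-1})\otimes\JJ(D_{i-1})$ vanishing to order $\lfloor b_i\rfloor$ along $Y_i$. As $D_d=(1-\varepsilon)D_G$ has trivial multiplier ideal, the result follows by descending induction on $i$.
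\end{proof}

\section{Almost all exponents are full}\label{sec:full}

This section contains the main step of the proof. We first fix notation, which we keep in Section \ref{sec:D}.

Let $(X,\Delta)$ and $L$ be as in Theorem \ref{thm:D}, assume that $d>0$, and let $B$ be a very ample divisor on $X$. We use the notation of Lemma \ref{lem:model}. Write
$$K_Y+\Theta\sim_\Q\pi^*(K_X+\Delta)+E,$$
where $E$ is effective, integral and $\pi$-exceptional, and $\Theta$ has simple normal crossings support and coefficients in $[0,1)$. Let $R$ be an effective divisor on $Y$ such that ${-}R$ is $\pi$-ample.

There are an ample $\Q$-divisor $A$ on $Z$ and an effective $\Q$-divisor $C$ such that
\begin{equation}\label{eq:C}
\pi^*B\sim_\Q g^*A+C\quad\text{and}\quad(Y,\Theta+2C)\text{ is klt}.
\end{equation}
Indeed, the first condition can be achieved since $\pi^*B$ is big. For the second, replace $A$ by $\delta A$ and $C$ by $\delta C+\frac{1-\delta}3C'$, where $0<\delta\ll1$ and $C'\in|3\pi^*B|$ is general.

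Now fix a very general point $o\in Z$, and set $G:=g^{-1}(o)$ and $F:=\pi(G)$. Then $F$ is a fibre of the nef reduction, it is normal, and $G\to F$ is birational. None of the divisors $\Theta,E,R,C$ contains $G$, the divisor $\Theta_G$ has simple normal crossings support, and $(G,\Theta_G+2C_G)$ is klt.

By simultaneous Diophantine approximation there are $t_m\to\infty$ and integers $x_{i,m}$ with $x_{i,m}-t_mx_i\to0$. Set
$$\textstyle H_m:=B+\sum_ix_{i,m}M_i.$$
Then $H_m\equiv t_mL+B_m$, where $B_m\to B$ in $N^1(X)_\R$. We may assume that all $B_m$ are ample and that $t_m\geq2$. Since $M_i|_F\sim0$, we may identify $\OO_F(H_m)$ with $\OO_F(B)$. Choose rational numbers $\eta_m\to0$ with $1/t_m\leq\eta_m\leq1/2$. As $L-(K_X+\Delta)$ is nef,
\begin{equation}\label{eq:eta}
\eta_mH_m-(K_X+\Delta)\quad\text{is ample}.
\end{equation}

Finally, set
$$S_m:=\{\val(D)\mid0\leq D\sim_\Q\pi^*H_m\}\subseteq\Q^d,$$
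and let $Q_m$ be its closure in $\R^d$. This is a convex set. It is compact, because effective divisors in a fixed numerical class have bounded multiplicities.

\begin{thm}\label{thm:full}
There are sequences $\rho_m\to\infty$ and $\lambda_m\to1$ such that for $m\gg0$:
\begin{enumerate}[\normalfont (a)]
\item $Q_m$ contains $\rho_m\Sigma$,
\item every lattice point of $\lambda_mQ_m$ is full for $\pi^*H_m$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $S_m^\circ\subseteq S_m$ be the set of all $\val(D)$ for which, in addition, $(G,\Theta_G+2D_G)$ is klt. Let $Q_m^\circ$ be its closure. Both $S_m$ and $S_m^\circ$ are closed under rational convex combinations. We will show that $Q_m^\circ$ is almost all of $Q_m$.

\medskip

\emph{Step 1.}
Set $A_m:=A+\sum_ix_{i,m}M_i'$. For $m\gg0$ the class $A_m-(t_mL_Z+\frac12A)$ is ample. By Lemma \ref{lem:model}(c) there are integers $\rho_m\to\infty$ with $\rho_m<\varepsilon(A_m;o)$. For large and divisible $k$, the divisor $kA_m$ separates $k\rho_m$-jets at $o$ by \cite[Theorem 5.1.17]{Laz04}. Hence, for each rational $w\in\rho_m\Sigma$, there is an effective divisor $D'\sim_\Q A_m$ with $\val(g^*D')=w$ and $(g^*D')_G=0$. By \eqref{eq:C}, the divisor $g^*D'+C$ shows that $w\in S_m^\circ$. Thus
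\begin{equation}\label{eq:simplex}
\rho_m\Sigma\subseteq Q_m^\circ\subseteq Q_m,
\end{equation}
which proves (a).

\medskip

\emph{Step 2.}
We claim that every $v$ which is full for $\pi^*H_m$ lies in $S_m^\circ$. Indeed, lift three general sections of the globally generated line bundle $\OO_G(\pi^*B)$ to sections $s_1,s_2,s_3$ with $\val(s_i)=v$. Set $D:=\frac13\operatorname{div}(s_1s_2s_3)$. Then $\val(D)=v$, and $(G,\Theta_G+2D_G)$ is klt by Bertini's theorem.

\medskip

\emph{Step 3.}
There is a rational number $\theta\in(0,1)$ such that $(G,\Theta_G+2\theta\Gamma)$ is klt for every effective $\Q$-divisor $\Gamma\equiv(\pi^*B)|_G$, since these divisors have bounded multiplicities. It is crucial that $\theta$ does not depend on $m$. Set
$$S_m':=(1-\eta_m)\big((1-\theta)S_m^\circ+\theta S_m\big).$$
We claim that $v\in\N^d$ is full for $\pi^*H_m$ whenever $v+\one\in S_m'$.

To see this, write $v+\one=\val(D)$ with
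$$D=(1-\eta_m)\big((1-\theta)D^\circ+\theta D'\big),$$
where $D^\circ$ and $D'$ are as in the definitions of $S_m^\circ$ and $S_m$. We have
$$\Theta_G+D_G\leq\tfrac12(\Theta_G+2D^\circ_G)+\tfrac12(\Theta_G+2\theta D'_G),$$
so $(G,\Theta_G+D_G)$ is klt. For rational $0<\delta\ll1$ the pair $(G,\Theta_G+D_G+\delta R_G)$ is still klt, and
$$\pi^*H_m+E-(K_Y+\Theta+D+\delta R)\sim_\Q\pi^*(\eta_mH_m-K_X-\Delta)-\delta R$$
is ample by \eqref{eq:eta}. By Proposition \ref{prop:lifting}, the vector $v$ is full for $\pi^*H_m+E$. All sections of this divisor are divisible by the equation of $E$, and $E$ does not contain $G$. Hence $v$ is full for $\pi^*H_m$.

\medskip

\emph{Step 4.}
Let $Q_m'$ be the closure of $S_m'$. As $S_m'$ is closed under rational convex combinations, it contains all rational interior points of $Q_m'$. By \eqref{eq:simplex} we have $\frac12\rho_m\Sigma\subseteq Q_m'$. Set $\tau_m:=4d/\rho_m$ and let $x\in(1-\tau_m)Q_m'$. Then $x+[0,2]^d\subseteq Q_m'$ by Lemma \ref{lem:convex}(a).

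If $v\in\Z^d$ satisfies $|v_i-x_i|<1$ for all $i$, then $v\in\N^d$ and $v+\one$ is an interior point of $Q_m'$. So $v$ is full by Step 3, and it lies in $Q_m^\circ$ by Step 2. The point $x$ is a convex combination of such $v$. Setting $\alpha_m:=(1-\tau_m)(1-\eta_m)$, we obtain
\begin{equation}\label{eq:self}
\alpha_m\big((1-\theta)Q_m^\circ+\theta Q_m\big)\subseteq Q_m^\circ,
\end{equation}
and all lattice points of the left hand side are full.

Let $h$ and $h^\circ$ be the support functions of $Q_m$ and $Q_m^\circ$. Then \eqref{eq:self} says that $\alpha_m\theta h\leq(1-\alpha_m+\alpha_m\theta)h^\circ$. In other words,
$$\mu_mQ_m\subseteq Q_m^\circ,\quad\text{where}\quad\mu_m:=\frac{\alpha_m\theta}{1-\alpha_m+\alpha_m\theta}.$$
Since $\alpha_m\to1$ and $\theta$ is fixed, we have $\mu_m\to1$. The left hand side of \eqref{eq:self} contains $\alpha_mQ_m^\circ$, so (b) holds with $\lambda_m:=\alpha_m\mu_m$.
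\end{proof}

\section{Proof of Theorem \ref{thm:D}}\label{sec:D}

In this section we count the sections of $\EE(kH_m)$, where either $\EE=\OO_X$, or $X$ is smooth and
$$\EE=\Omega_X^{p_1}\otimes\dots\otimes\Omega_X^{p_r},\qquad 0\leq p_j\leq n:=\dim X.$$
The lower bound comes from differentiating the sections found in Theorem \ref{thm:full}. The upper bound follows from the lower bound for the complementary forms.

We first define leading terms of forms. If $X$ is smooth, then the nef reduction is a proper submersion near $F$, so we may use coordinates $(y,z)$ on $X$. Set
$$\VV:=\Omega_F^1\oplus\bigoplus_{i=1}^d\OO_F\,\frac{\dd z_i}{z_i},\qquad\EE_0:=\bigwedge\nolimits^{p_1}\VV\otimes\dots\otimes\bigwedge\nolimits^{p_r}\VV.$$
A non-zero section $\omega$ of $\EE(kH_m)$ has a local expansion $\sum_{v\in\N^d}\omega_vz^v$, where $\omega_v$ is a tensor in the $\dd y_j$ and the $\dd z_i/z_i$ whose coefficients depend only on $y$. A change of the frame or of the coordinates $y$ transforms $\omega_vz^v$ as a section of $\EE_0(kB)$, up to terms with larger exponents. This holds since the $\dd z_i$ which appear in such a change equal $z_i\cdot\dd z_i/z_i$. So $\omega$ has a well-defined leading exponent $\val(\omega)$ and a leading coefficient in $H^0(F,\EE_0(kB))$.

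For $\EE=\OO_X$ and arbitrary $X$, we set $r=0$ and $\EE_0=\OO_F$, and we take leading terms on $Y$.

In both cases, let $\Lambda_v(\EE,k)\subseteq H^0(F,\EE_0(kB))$ be the vector space consisting of zero and of the leading coefficients of the sections of $\EE(kH_m)$ with leading exponent $v$. These spaces depend on $m$. They are compatible with tensor and wedge products, and
\begin{equation}\label{eq:sum}
h^0\big(X,\EE(kH_m)\big)=\sum_{v}\dim\Lambda_v(\EE,k).
\end{equation}

\begin{lem}\label{lem:lower}
Let $k$ be sufficiently large in terms of $\EE$, and let $0<\varepsilon<1$. Then for $m\gg0$ we have $\Lambda_v(\EE,k)=H^0(F,\EE_0(kB))$ for all lattice points $v\in2k\one+(1-\varepsilon)kQ_m$.
\end{lem}

\begin{proof}
Let $e_1,\dots,e_d$ be the standard basis of $\Z^d$. Set $u:=\lfloor v/k\rfloor$ and $u':=v-(k-1)u$. The points $u$, $u\pm e_i$ and $u'$ lie in
$$(v/k-2\cdot\one)+[0,k+2]^d.$$
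By Lemma \ref{lem:convex}(a) this cube is contained in $\lambda_mQ_m$ when $m$ is large, independently of $v$. So all these points are full for $\pi^*H_m$ by Theorem \ref{thm:full}.

Assume for the moment that $X$ is smooth. Let $s$ and $s'$ be sections of $H_m$ with leading terms $\sigma z^w$ and $\sigma'z^{w'}$. The section $s\,\dd s'-s'\,\dd s$ of $\Omega_X^1(2H_m)$ has no exponents smaller than $w+w'$, and its coefficient at $z^{w+w'}$ is
$$\sigma\,\dd\sigma'-\sigma'\,\dd\sigma+\sigma\sigma'\sum_i(w_i'-w_i)\frac{\dd z_i}{z_i}.$$
Take $(w,w')=(u,u)$ and $(w,w')=(u-e_i,u+e_i)$. We see that $\Lambda_{2u}(\Omega_X^1,2)$ contains the space $U$ spanned by all
$$\sigma\,\dd\sigma'-\sigma'\,\dd\sigma\quad\text{and}\quad\sigma\sigma'\,\frac{\dd z_i}{z_i},\qquad\sigma,\sigma'\in H^0(F,B|_F).$$
This space does not depend on $m$ or $v$. It generates $\VV(2B)$, since $B$ is very ample.

Set $p:=\sum p_j$. Then $U^{\otimes p}$ generates $\EE_0(2pB)$; for $r=0$ we read $U^{\otimes0}=\C$, and no smoothness is needed. By Serre vanishing on the projective space containing $F$, the multiplication map
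$$U^{\otimes p}\otimes H^0(F,B|_F)^{\otimes(k-2p)}\to H^0\big(F,\EE_0(kB)\big)$$
is surjective for $k\gg0$. Its image lies in $\Lambda_v(\EE,k)$, because
$$v=p\cdot2u+(k-2p-1)u+u'.\qedhere$$
\end{proof}

\begin{prop}\label{prop:count}
For each sufficiently large $k$ we have
$$\lim_{m\to\infty}\frac{h^0\big(X,\EE(kH_m)\big)}{\vol(Q_m)}=k^d\,h^0\big(F,\EE_0(kB)\big).$$
\end{prop}

\begin{proof}
By \eqref{eq:sum}, Lemma \ref{lem:lower} and Lemma \ref{lem:convex}(b), the lower limit is at least the right hand side. It remains to show that at most $(k^d+o(1))\vol(Q_m)$ leading exponents occur. If $r=0$, then they all lie in $kQ_m$ and we are done. So assume that $X$ is smooth, and set
$$\EE':=\Omega_X^{n-p_1}\otimes\dots\otimes\Omega_X^{n-p_r}.$$
The wedge product gives a pairing $\EE\otimes\EE'\to\OO_X(rK_X)$. On leading coefficients it induces the perfect pairing $\EE_0\otimes\EE_0'\to(\det\VV)^{\otimes r}$.

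Fix $\ell$ such that $\EE_0'(\ell B)$ is globally generated and Lemma \ref{lem:lower} applies to $\EE'$ and $\ell$. Then fix $0<\varepsilon<1/2$ and let $m\gg0$. Let $\omega$ be a non-zero section of $\EE(kH_m)$, and set $w:=\val(\omega)$.

For every lattice point $v\in2\ell\one+(1-\varepsilon)\ell Q_m$, there is a section $\omega'$ of $\EE'(\ell H_m)$ with $\val(\omega')=v$ whose leading coefficient pairs non-trivially with that of $\omega$. Their product is a non-zero section $s$ of the line bundle $\OO_X(rK_X+(k+\ell)H_m)$. Computed in a local frame of this line bundle, as in Section \ref{sec:lifting}, its leading exponent is $w+v-r\one$.

By \eqref{eq:eta}, the divisor $\eta_mH_m-K_X$ is $\Q$-linearly equivalent to an effective divisor which does not contain $F$. Adding $r$ times this divisor to $\operatorname{div}(s)$ gives
\begin{equation}\label{eq:pair}
w+v-r\one\in(k+\ell+r\eta_m)Q_m.
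\end{equation}
If $x\in(1-2\varepsilon)\ell Q_m$, then $x+\one$ is a convex combination of lattice points of $x+[0,2]^d\subseteq(1-\varepsilon)\ell Q_m$. So \eqref{eq:pair} implies
$$w+(2\ell+1-r)\one+(1-2\varepsilon)\ell Q_m\subseteq(k+\ell+r\eta_m)Q_m.$$
Comparing support functions, we obtain
$$w+(2\ell+1-r)\one\in(k+2\varepsilon\ell+r\eta_m)Q_m.$$
By Lemma \ref{lem:convex}(b), there are at most $\big((k+2\varepsilon\ell)^d+o(1)\big)\vol(Q_m)$ such vectors $w$. We conclude by letting $\varepsilon\to0$.
\end{proof}

We can now compare this count with Riemann-Roch.

\begin{proof}[Proof of Theorem \ref{thm:D}]
If $d=0$, then $L\equiv0$ and $F=X$, and we take $c=1$. So let $d>0$. Since the claims are polynomial identities in $k$, we may assume that $B$ is very ample.

Let $\EE$ be as above and fix $k\gg0$. By Fujita's vanishing theorem \cite[Theorem 1.4.35]{Laz04}, the sheaf $\EE(kH_m)$ has no higher cohomology for $m\gg0$. Since $kH_m\equiv kt_mL+kB_m$ and $B_m\to B$, formula \eqref{eq:P} gives
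$$\lim_{m\to\infty}\frac{h^0\big(X,\EE(kH_m)\big)}{t_m^\nu}=k^\nu P_\EE(kB).$$
Together with Proposition \ref{prop:count}, this shows that $c:=\lim\vol(Q_m)/t_m^\nu$ exists and that
\begin{equation}\label{eq:main}
P_\EE(kB)=c\,k^{d-\nu}\,\chi\big(F,\EE_0(kB)\big).
\end{equation}
This holds for $k\gg0$, hence for all $k$. The constant $c$ does not depend on $\EE$. It is positive because $L^\nu\cdot B^{n-\nu}>0$. For $\EE=\OO_X$ we obtain (a).

Assume now that $X$ is smooth. The normal bundle of $F$ is trivial, so $\VV$, $\Omega_F^1$ and $\Omega_X^1|_F$ have the same Chern classes. By \eqref{eq:HRR}, the identity \eqref{eq:main} is therefore (b) for $\gamma=\ch(\EE)\td$.

It remains to see that these classes span all polynomials in the Chern classes, modulo terms of degree larger than $n$. Let $a_1,\dots,a_n$ be the formal Chern roots of $\Omega^1_X$. The classes $\ch(\Omega_X^p)$ are the elementary symmetric functions of the $e^{a_i}$. The algebra they generate contains the elementary symmetric functions of the $e^{a_i}-1$, whose lowest terms are the Chern classes up to sign. So it is the whole truncated algebra. As $\td$ is invertible, (b) follows.
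\end{proof}

\section{Proofs of Theorems \ref{thm:A} and \ref{thm:C}}

It remains to pass from the equality $n(X,L)=\nu(X,L)$ to semiampleness. For rational divisors this follows quickly from Theorem \ref{thm:abundant}. The reduction to that case is the usual argument with lengths of extremal rays, which goes back to Shokurov.

\begin{prop}\label{prop:semiample}
In the situation of Theorem \ref{thm:D}, assume that $d=\nu$. Then $L$ is numerically equivalent to a semiample divisor. If moreover $H^1(F,\OO_F)=0$, then $L$ is semiample.
\end{prop}

\begin{proof}
The case $d=0$ is clear, so assume that $d>0$ and use the notation of Lemma \ref{lem:model}. The divisor $L_Z$ is big, since its numerical dimension is $\nu=\dim Z$. Let $V\subseteq N^1(X)_\R$ be the span of the $M_i$, and let $V_0\subseteq V$ be the smallest rational subspace containing $L$.

\medskip

\emph{Step 1.}
We show that all classes in $V_0$ close to $L$ are nef.

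Rational classes in $V$ close to $L$ come from big classes on $Z$, so they contain effective $\Q$-Cartier divisors. Choose such divisors $D_j$ which form a basis of $V$ in which $L$ has positive coordinates. After rescaling, all pairs $(X,\Delta+D_j)$ are klt. The classes $L+D_j$ also form a basis in which $L$ has positive coordinates. Let $\mathcal U\subseteq V$ be a compact neighbourhood of $L$ on which the latter coordinates are positive.

Consider an extremal ray of $\overline{\operatorname{NE}}(X)$ on which some $\xi\in\mathcal U$ is negative. Then some $L+D_j$ is negative on it. So is $K_X+\Delta+D_j$, as $L-(K_X+\Delta)$ is nef. By the Cone theorem the ray is spanned by curves; let $\Gamma$ be one of minimal degree. The bound on the length of extremal rays \cite{Kaw91} gives
$$(L+D_j)\cdot\Gamma\geq(K_X+\Delta+D_j)\cdot\Gamma\geq-2\dim X\quad\text{for all }j.$$
Since $\xi\cdot\Gamma<0$, the numbers $(L+D_j)\cdot\Gamma$ are also bounded above, independently of $\xi$ and of the ray. Hence the integers $M_i\cdot\Gamma$ take finitely many values.

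Thus nefness on $\mathcal U$ is defined by finitely many rational linear forms. Each of them is positive on $L$ or vanishes on $V_0$, which proves the claim.

\medskip

\emph{Step 2.}
Write $\sum x_iM_i$ as a convex combination, with positive coefficients, of rational combinations $L'$ of the $M_i$ whose classes lie in $V_0$ and are close to $L$. By Step 1, both $L'$ and $2L'-L$ are nef. Hence so is $2L'-(K_X+\Delta)$. Moreover, $\pi^*L'$ is $\Q$-linearly equivalent to the pullback of a nef and big divisor on $Z$, so $\kappa(X,L')=\nu(X,L')$. By Theorem \ref{thm:abundant}, each $L'$ is semiample. This proves the first statement.

Assume that $H^1(F,\OO_F)=0$. As $F$ has rational singularities, the Albanese map of $Y$ contracts the general fibre of $g$. Therefore $\Pic^0(Y)=g^*\Pic^0(Z)$. The previous paragraph then applies to $L'+P$ for every numerically trivial $\Q$-Cartier divisor $P$, and shows that $L'+P$ is semiample. By convexity, the same holds if $P$ is a numerically trivial $\R$-Cartier divisor. Since $L-\sum x_iM_i\equiv0$, the divisor $L$ is semiample.
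\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Set $k=0$ in Theorem \ref{thm:D}. By assumption, the left hand side is non-zero in part (a), or in part (b) for some $\gamma$. This forces $d=\nu$. It also shows that $\chi(F,\OO_F)\neq0$, or that $F$ is smooth and has a non-zero Chern number.

The pair $(F,\Delta|_F)$ is klt. The divisor ${-}(K_F+\Delta|_F)\equiv(L-K_X-\Delta)|_F$ is nef. So $H^1(F,\OO_F)=0$ by Lemma \ref{lem:albanese}, and $L$ is semiample by Proposition \ref{prop:semiample}.
\end{proof}

\begin{proof}[Proofs of Theorem \ref{thm:A} and Corollary \ref{cor:B}]
Theorem \ref{thm:A} is Theorem \ref{thm:C}(b) for $\Delta=0$ and $L={-}K_X$.

For Corollary \ref{cor:B}, recall that the powers of a nef class are represented by closed positive currents. Hence $\nu:=\nu(X,{-}K_X)$ is the largest $j$ such that $c_1(X)^j\neq0$ in $H^{2j}(X,\R)$. It follows that $\nu(X',{-}K_{X'})=\nu$.

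The class $c_1(X)^\nu$ is a positive multiple of the class of a general fibre of the anticanonical fibration, and this fibre has trivial normal bundle. So $X$ has a non-zero Chern number divisible by $c_1^\nu$. The same then holds for $X'$, and Theorem \ref{thm:A} applies.
\end{proof}

\end{document}
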